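# Negatively curved Lie foliations and commensurators of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a minimal Lie foliation whose leaves are simply connected, negatively curved and of dimension at least three is, up to leafwise homotopy equivalence, a suspension or an arithmetic homogeneous foliation. No local symmetry is assumed. In dimension two this fails, even when every leaf is the Poincaré disk. The proof is a general uniformity theorem for groups mapping densely to a locally compact group. It also proves the conjecture of Lazarovich, Krishna and Mj that the abstract commensurator of a geometrically rigid hyperbolic group acts by uniform quasi-isometries.

## 1. Introduction

### 1.1 Known results

Let $G$ be a simply connected Lie group. A $G$-Lie foliation $\mathcal F$ of a closed connected manifold $M$ is given by a fibre bundle $\mathrm{dev}:\widetilde M\to G$, equivariant under a homomorphism $\mathrm{hol}:\pi_1M\to G$. The fibres are the universal covers of the leaves, and $\ker\mathrm{hol}$ is the fundamental group of a leaf. The foliation is minimal when $\mathrm{hol}$ has dense image. By Molino's theory, every minimal Riemannian foliation is a quotient of such a foliation.

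The standard examples are the spaces $\Gamma\backslash(E\times G)$, foliated by the images of the sets $E\times\{g\}$. Here a group $H$ acts properly and cocompactly on a contractible space $E$, and $\Gamma<H\times G$ is a cocompact lattice acting freely on $E\times G$. If $H$ is discrete, this is a *suspension*. If $E$ is a symmetric space and $H$ acts isometrically, it is *homogeneous*. The main question of the subject is how representative such examples are [Gh].

Zimmer [Zi] proved that the holonomy group is arithmetic when the leaves are symmetric spaces of higher rank. Meigniez and Nozawa [MN] proved that a minimal Lie foliation is homogeneous, up to a finite cover, when its leaves are locally symmetric of noncompact type with no $\mathbf H^2$ factor. They asked whether the quasi-isometric version of their theorem holds for real and complex hyperbolic spaces (Problem 3). They also asked whether leaves isometric to the Poincaré disk force homogeneity (Problem 1). A non-homogeneous example with hyperbolic leaves that are not simply connected was given in [HMM].

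There is a parallel question in group theory. A one-ended hyperbolic group is *geometrically rigid* if its boundary has no cut pair. Such a group has finite outer automorphism group [Pau]. Lazarovich, Krishna and Mj [LKM], interpreting [Gr, 0.3.C], conjectured that all isomorphisms between its finite-index subgroups are induced by quasi-isometries with the same constants. They proved a bound on the average distortion when the group is residually finite.

### 1.2 New results

Say that $\mathcal F$ is *negatively curved* if some continuous metric on $M$ is smooth, with curvature at most $-1$, on every leaf. Say that it is *modelled on* $\Gamma\backslash(E\times G)$ if $\Gamma=\pi_1M$ and an equivariant map $(f,\mathrm{dev}):\widetilde M\to E\times G$ induces a homotopy equivalence on each leaf. Then $\mathcal F$ is the pullback of the model foliation.

**Theorem A.** *Let $\mathcal F$ be a minimal, negatively curved $G$-Lie foliation of dimension $n\ge3$ on a closed manifold $M$. Then $\pi_1M$ is a cocompact lattice in $H\times G$, where $H$ is a locally compact group of homeomorphisms of $S^{n-1}$. If the leaves are simply connected, or if $n\le4$, then $H$ is a Lie group. Whenever $H$ is a Lie group, one of the following holds.*

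1. *$H$ is a discrete hyperbolic group, $G$ covers a compact group $G'$, and $\mathcal F$ is modelled on the suspension of a homomorphism $H\to G'$.*
2. *$H$ is open in the isometry group of a rank one symmetric space, and $\mathcal F$ is modelled on a homogeneous foliation. The image of $\pi_1M$ in $H\times\bar G$ is an irreducible arithmetic lattice, where $\bar G$ is the largest centre-free semisimple quotient of $G$ without compact factors.*

The Hilbert–Smith conjecture says that $H$ is always a Lie group. A proof has been announced in [O]. We do not use it.

**Theorem B.** *Let $E$ be $\mathbf H^d_{\mathbb R}$ with $d\ge3$, or $\mathbf H^d_{\mathbb C}$ with $d\geq2$. If the universal covers of the leaves of a minimal $G$-Lie foliation on a closed manifold are quasi-isometric to $E$, then a finite cover is a faithful pullback of a homogeneous foliation $\Gamma\backslash(E\times G)$.*

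Here *faithful* means that the preimage of each leaf is a single leaf. This answers Problem 3 of [MN] for irreducible spaces.

**Theorem C.** *Let $\Lambda$ be a geometrically rigid hyperbolic group. There is $C$ such that every isomorphism $\phi$ between finite-index subgroups of $\Lambda$ admits a $\phi$-equivariant $(C,C)$-quasi-isometry $\Lambda\to\Lambda$.*

**Theorem D.** *There is a minimal $(\mathrm{SU}(2)\times\mathbb R)$-Lie foliation of a closed $6$-manifold whose leaves, for a continuous metric, are all isometric to the Poincaré disk, and no finite cover of which is a faithful pullback of a homogeneous foliation.*

Theorem C is the conjecture of [LKM]. Theorem D answers the question in Problem 1 of [MN] negatively. The special case $G=\mathrm{PSL}(2,\mathbb R)$ of that question is not settled here.

### 1.3 The uniformity theorem

Let $\Gamma$ be a countable group, $G$ any locally compact second countable group, and $\iota:\Gamma\to G$ a homomorphism with dense image. Write $\gamma h$ for $\iota(\gamma)h$. Fix a symmetric, open, relatively compact identity neighbourhood $U\subset G$ and a finite symmetric set $S\subset\Gamma\setminus\{1\}$.

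For $h\in G$, let $X_h$ be the graph with vertex set $\{x\in\Gamma:x^{-1}h\in U\}$, in which $x$ and $xs$ are adjacent for $s\in S$. Call $(U,S)$ *admissible* if, for each $f\in\Gamma$, the distance from $1$ to $f$ is bounded over all graphs $X_h$ containing both. This is a form of Haefliger's compact generation.

Call a compact metric space *rigid* if it has more than one point, is connected and locally connected, and no point disconnects a connected open subset. Spheres of dimension at least two are rigid. So are the boundaries of geometrically rigid hyperbolic groups (see [Bo]).

**Main Theorem.** *Suppose $(U,S)$ is admissible and $X_1$ is Gromov hyperbolic with rigid boundary $Z$. Then there is $C$ such that, under the natural action of $\Gamma$ on $Z$, every element is induced by a $(C,C)$-quasi-isometry of $X_1$. The closure $H$ of the image of $\Gamma$ in $\mathrm{Homeo}(Z)$ is locally compact and quasi-isometric to $X_1$. The map $\Gamma\to H\times G$ has finite kernel, and its image is a cocompact lattice.*

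The proof has three steps. An inequality for harmonic measures (§4) bounds the average distortion between $X_h$ and $X_{hg}$, independently of $g$ (§5). This gives a Morse lemma that holds with high probability (§6). A stationary measure then turns the probabilistic bounds into uniform ones (§7).

The counting in §5 is analogous to that of [LKM], which builds on ideas of Delzant. Barycentres of boundary measures are used in the spirit of [BCG]. The proof of Proposition 5.3(c) is a quantitative form of the principle that a nonamenable measured equivalence relation cannot select an end [Ad].

## 2. The graphs $X_h$

In §§2–7 we assume the hypotheses of the Main Theorem. Positive constants $C,c$ may change from line to line. They depend only on $(\iota,U,S)$, and **never on elements $g,h,k$ of $G$**. Standard facts about hyperbolic spaces can be found in [GH].

**Short maps.** Left multiplication by $\gamma$ is an isomorphism $X_h\to X_{\gamma h}$. Call a map $X_h\to X_k$ *short* if it has the form $x\mapsto xf(x)$, with $f(x)$ in a finite set $F$. By admissibility, the graphs are connected, short maps are Lipschitz, and any two short maps are at bounded distance. The bounds depend only on the finite sets involved.

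For compact $K\subset G$, density gives a finite set $F$ with $UK\subset\iota(F)U$. So short maps exist whenever $h^{-1}k\in K$, and they are quasi-isometries with constants depending only on $K$. We choose them to fix common vertices.

Short maps identify all the boundaries $\partial X_h$ with $Z$. Left multiplication then defines the action of $\Gamma$ on $Z$. We also have:

> **(U)** For $x\in X_h$, multiplication by $x^{-1}$ followed by a short map is a $(C,C)$-quasi-isometry $(X_h,x)\to(X_1,1)$.

In particular the $X_h$ are uniformly hyperbolic. Their degrees are at most $|S|$.

**Visual metrics.** For a small fixed $\varepsilon>0$, the usual chain construction gives metrics $\rho_x$ on the compact space $\bar X_h=X_h\cup Z$ such that
$$c\,2^{-\varepsilon(a|b)_x}\le\rho_x(a,b)\le2^{-\varepsilon(a|b)_x}\qquad(a\neq b).$$
Here $X_h$ stands for its vertex set and $(a|b)_x$ is the Gromov product. By (U), the spaces $(Z,\rho_x)$ are all homeomorphic with uniform moduli of continuity. Fix $p\ge2$ so large that $\sum_y2^{-p\varepsilon d(x,y)}\le C$ in every $X_h$.

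**Centres.** Let $T$ and $Q$ be the spaces of distinct triples and distinct quadruples in $Z$. A triple $t$ has a centre $m_h(t)$ in $X_h$. This is an equivariantly defined set of diameter at most $C$, which we treat as a point. For $t=(a_1,a_2,a_3)$ and $y\in X_h$,
$$\min_{i\ne j}\rho_y(a_i,a_j)\le C\,2^{-\varepsilon d(y,m_h(t))}.\tag{2.1}$$
Fix $t_0\in T$. By (U), every $x\in X_h$ is within $C$ of $m_h(xt_0)$. For $q\in Q$, let $\ell_h(q)$ be the diameter of the union of the centres of its four triples.

The action of $\Gamma$ on $T\times G$ is proper, because the centres $m_h(t)$ lie in a finite subset of $\Gamma$ when $(t,h)$ ranges over a compact set. It is cocompact, because the inverse of a centre moves $(t,h)$ into a fixed compact set.

**Mass transport.** Normalise left Haar measure so that $U$ has measure one. For a measurable $\Gamma$-invariant function $\Phi(h,x)\ge0$, defined for $x\in X_h$, put $\mathbb E\Phi=\int_U\Phi(u,1)\,du$. We call $1\in X_u$ the *root*. Vertices below are chosen measurably and equivariantly: we choose at the root, using an enumeration of $\Gamma$, and then translate.

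If $\Psi(h,x,y)\ge0$ is invariant, with $x\in X_h$ and $y\in X_{hg}$, then
$$\int_U\sum_y\Psi(u,1,y)\,du=\Delta(g)\int_U\sum_x\Psi(ug^{-1},x,1)\,du,\tag{2.2}$$
where $\Delta$ is the modular character, with the appropriate convention. To see this, substitute $u'=y^{-1}ug$ and $x=y^{-1}$ in the term indexed by $y$.

Finally, fix any $x\in X_h$. For $u\in U$, let $x^u\in xF$ be its image under the short map to $X_{hu}$. Left invariance of Haar measure gives
$$\int_U\Phi(hu,x^u)\,du\le|F|\,\mathbb E\Phi\le C\,\mathbb E\Phi.\tag{2.3}$$
Thus estimates at the root hold at every prescribed vertex, after a random perturbation of $h$.

## 3. Harmonic measure

In §§3–4, $X$ is any one of the graphs $X_h$.

Given $\omega\in Z$ and $r,R>0$, call $x'$ a *child* of $x$ if $d(x,x')=R$ and $(x'|\omega)_x\le r$. Then $x$ lies within $2r+C$ of the point at distance $R$ on a ray $[x',\omega)$. So each vertex has at most $N_0(r)$ parents, **independently of $R$**.

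Since $Z$ is perfect, (U) gives an $r$ such that, for any $N$ and all large $R$, every vertex has at least $N$ children. Take $N=2N_0(r)$. Then the $R$-neighbourhood of any finite set is at least twice as large as the set. So the graphs are uniformly nonamenable.

Let $P$ be the symmetric random walk that moves to each neighbour with probability $1/(2|S|)$ and otherwise stays put. Cheeger's inequality [Wo, §10] and interpolation give a uniform bound
$$\|P\|_{\ell^p\to\ell^p}\le\kappa<1.$$

**Lemma 3.1.** *The measures $P^n(x,\cdot)$ converge to probability measures $\nu_x$ on $Z$ with the following properties.*

(a) *$\nu_x=\sum_{x'}P(x,x')\nu_{x'}$. In particular $\nu_{x'}\le2|S|\nu_x$ for neighbours $x,x'$. Also $\nu_x\to\delta_\xi$ as $x\to\xi\in Z$.*

(b) *For $\zeta\in\bar X$, the set $\{a:(a|\zeta)_x\ge r\}$ has measure at most $C2^{-cr}$. This holds for $\nu_x$, and for the law of the walk from $x$ at any almost surely finite stopping time.*

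(c) *If $\psi:Z^2\to[0,1]$ is continuous and vanishes near the diagonal, then $x\mapsto\iint\psi\,d\nu_x\,d\nu_x$ belongs to $\ell^p(X)$.*

*Proof.* If $f$ is $1$-Lipschitz for some $\rho_o$, then $\|Pf-f\|_p\le C$. Hence $P^nf$ converges to a harmonic function $\hat f$ with $\hat f-f\in\ell^p$. Lipschitz functions are dense in $C(\bar X)$, and $P^n(x,y)\le\kappa^n$. This gives the measures $\nu_x$ and proves (a).

For (b), we may assume that $r$ is large and that the set is nonempty. Take $o\in[x,\zeta]$ at distance $\lfloor r/2\rfloor$ from $x$. On the set in question, $\rho_o(x,\cdot)\ge c_1$ for a uniform $c_1>0$. The function $f=(\rho_o(x,\cdot)-c_1/2)_+$ vanishes on the ball $B(x,r/4)$. Its expectation at any stopping time, or under $\nu_x$, is therefore at most
$$\sum_{j\ge0}P^j|Pf-f|(x)\le C\kappa^{r/4}.$$

For (c), compactness gives finitely many Lipschitz functions $f_i$ with $\psi(a,b)\le\sum_i(f_i(a)-f_i(b))^2$. The double integral of the $i$-th term is $2(\widehat{f_i^2}-\hat f_i^{\,2})$, which lies in $\ell^p$. ∎

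## 4. A three-point inequality

The rigidity of $Z$ enters through the following statement. Balls are taken in any of the metrics $\rho_x$.

> **(R)** For every $s_0>0$ there is $s_1>0$ such that, for every $N$ and $s_2>0$, there is $s_3>0$ with the following property. If $\omega\in Z$ and $F\subset Z$ has at most $N$ points, then $Z\setminus(B(\omega,s_0)\cup B(F,s_2))$ lies in a connected subset of $Z\setminus(B(\omega,s_1)\cup B(F,s_3))$.

By (U), it suffices to check this for one metric. In a connected, locally connected, locally compact space, every compact set lies in a relatively compact connected open set. Apply this first in $Z\setminus\{\omega\}$, obtaining a set $\Omega$, and then in the connected set $\Omega\setminus F$. If we start with radii $s_0/2$ and $s_2/2$, the same sets work for all nearby $\omega$ and $F$. Compactness gives uniform $s_1$ and $s_3$.

**Lemma 4.1.** *For every small $\theta>0$ there is $r$ such that, for every $N$, there is $R$ with the following property. Let $\omega\in Z$, and let $A\subset Z$ be a Borel set with $\theta\le\nu_x(A)\le1-\theta$. Then $x$ has at least $N$ children $x'$ with $\theta/2\le\nu_{x'}(A)\le1-\theta/2$.*

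*Proof.* Call a vertex $v$ *low* if $\nu_v(A)<\theta/2$, *high* if $\nu_v(A)>1-\theta/2$, and *mixed* otherwise. Let $\Sigma$ be the sphere of radius $R$ about $x$.

With $s=C2^{-\varepsilon R}$, every point of $Z$ is within $\rho_x$-distance $s$ of $\Sigma$. Every $v\in\Sigma$ is within $s$ of some $\xi(v)\in Z$, since $v$ is near the centre of a triple. Vertices of $\Sigma$ at $\rho_x$-distance at most $3s$ are at graph distance at most $C$. For small $\theta$, Lemma 3.1(a) shows that such a pair cannot consist of a low and a high vertex.

By Lemma 3.1(b), choose $s_0$ so that the walk from $x$ first hits $\Sigma$ inside $B(\omega,2s_0)$ with probability at most $\theta/8$. Take $s_1$ from (R), and put $r=\varepsilon^{-1}\log_2(2/s_1)$. Given $N$, choose $s_2$ so that the same bound holds for $B(F,2s_2)$ whenever $|F|\le N$. Take $s_3$ from (R). Finally take $R$ so large that $2s<\min_i s_i$.

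Suppose that $x$ has fewer than $N$ mixed children, and let $F$ be their image under $\xi$. Let $\Omega$ be the connected set given by (R). A vertex of $\Sigma$ within $s$ of $\Omega$ is a child of $x$ and is not mixed. By connectedness, all such vertices have the same type. Replacing $A$ by its complement if necessary, assume they are low.

Then every vertex of $\Sigma$ outside $B(\omega,2s_0)\cup B(F,2s_2)$ is low. Optional stopping gives $\nu_x(A)\le\theta/2+\theta/4$, a contradiction. ∎

For a continuous pseudometric $\rho\le1$ on $Z$, put $\rho_{\min}(a_1,a_2,a_3)=\min_{i\neq j}\rho(a_i,a_j)$ and
$$I(x)=\iint\rho\,d\nu_x^2,\qquad W(x)=\iiint\rho_{\min}\,d\nu_x^3.$$

**Proposition 4.2.** *There are $\alpha_0,C>0$, independent of $\rho$, with the following property. If $w:X\to(0,\infty)$ is bounded and $w(x)\le(1+\alpha_0)w(x')$ for all neighbours $x,x'$, then*
$$\sum_xw(x)I(x)^p\le C\sum_xw(x)W(x)^p.$$

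*Proof.* Fix $\eta>0$, and put $\psi=(\rho-\eta)_+$ and $J(x)=\iint\psi\,d\nu_x^2$. By monotone convergence, it suffices to prove the inequality for $J$, with $C$ independent of $\eta$. Write $\|\cdot\|$ for the norm of $\ell^p(X,w)$. Lemma 3.1(c) gives $\|J\|<\infty$.

We will choose a small $\theta$ and a large $K$. For a vertex $x$, write $\nu=\nu_x$ and
$$B=\big\{a:\ \nu\{a':\psi(a,a')>\theta J(x)\}\le\theta\big\}.$$

*Case 1: $J(x)\le KW(x)$.* This bound will be used as it stands.

*Case 2: $\nu(B)\ge1/2$.* Harmonicity gives
$$PJ(x)-J(x)=\sum_{x'}P(x,x')\iint\psi\,d(\nu_{x'}-\nu)^2.$$
The measure $\nu_{x'}-\nu$ has total mass zero, and its absolute value is at most $2|S|\nu$. So, for any $a$, we may replace the integrand $\psi(a',a'')$ by $\psi(a',a'')-\psi(a,a')-\psi(a,a'')$. By considering which side of the triangle is shortest, we get
$$|\psi(a',a'')-\psi(a,a')-\psi(a,a'')|\le2\rho_{\min}(a,a',a'')+2\min\{\psi(a,a'),\psi(a,a'')\}.$$
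For $a\in B$, the last minimum has $\nu^2$-integral at most $\theta J(x)+\theta\int\psi(a,\cdot)\,d\nu$. Averaging over $a\in B$ gives
$$J(x)\le PJ(x)+C_1\theta J(x)+C_1W(x),$$
where $C_1$ does not depend on $\theta$ or $K$.

*Case 3: neither of the above.* The set $\mathcal E=\{\psi>\theta J(x)\}$ has $\nu^2$-measure at least $\theta/2$. Put $s=\theta J(x)/4$. For $(a,a')\in\mathcal E$, let $A$ and $A'$ be the closed $\rho$-balls of radius $s$ about $a$ and $a'$. They are disjoint. Let $D=Z\setminus(A\cup A')$.

On $D$ we have $\rho_{\min}(a,a',\cdot)\ge s$. So some $(a,a')\in\mathcal E$ satisfies
$$\nu(D)\le\frac{2W(x)}{s\theta}\le\frac8{K\theta^2}.$$
Fix $\omega\in Z$. Take $r$ and $R$ from Lemma 4.1, applied to $\theta/8$ and to a number $N$ chosen below. Choose $K$ so large that $8(2|S|)^R/(K\theta^2)\le\theta/32$.

The set $\mathcal E$ misses $A\times A$ and $A'\times A'$, so $\theta/2\le2\nu(A)\nu(A')+2\nu(D)$. Hence $\nu(A)$ and $\nu(A')$ are both at least $\theta/8$. By Lemma 4.1, $x$ has $N$ children with $\theta/16\le\nu_{x'}(A)\le1-\theta/16$. These satisfy $\nu_{x'}(D)\le\theta/32$, and hence $\nu_{x'}(A')\ge\theta/32$. Since $\psi\ge\theta J(x)/2$ on $A\times A'$, each of them has
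$$J(x')\ge\theta^3J(x)/512.$$
Let $J_3$ be the restriction of $J$ to the vertices of Case 3. Counting parents gives
$$\|J_3\|^p\le(512/\theta^3)^p(1+\alpha_0)^R\,\frac{N_0(r)}N\,\|J\|^p.$$

Now put $\tau=(1-\kappa)/4$ and choose the constants in order. Take $\theta$ small with $C_1\theta\le\tau$; this determines $r$. Take $N$ with $2(512/\theta^3)^pN_0(r)/N\le\tau^p$; this determines $R$ and $K$. Take $\alpha_0\le\tau$ with $(1+\alpha_0)^R\le2$.

Then $\|J_3\|\le\tau\|J\|$ and $\|PJ\|\le(\kappa+\tau)\|J\|$. In all three cases,
$$J\le PJ+C_1\theta J+J_3+(K+C_1)W.$$
Taking norms gives $\tau\|J\|\le(K+C_1)\|W\|$. ∎

## 5. Average distortion

Fix $g\in G$. For $x\in X_h$ and $y\in X_{hg}$, let $I(x,y)$ and $W(x,y)$ be the quantities of §4 for $\rho=\rho_y$. Thus the measure comes from $X_h$ and the metric from $X_{hg}$. Put
$$\lambda(x)=\sum_{y\in X_{hg}}I(x,y)^p.$$

**Lemma 5.1.** *We have $\lambda\ge c$. There are equivariant maps $b:X_h\to X_{hg}$ that extend continuously by the identity of $Z$ and satisfy $d(bx,bx')\le C\lambda(x)$ for neighbours $x,x'$.*

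*Proof.* Fix $o\in X_{hg}$. The measure $\nu_x$ has no atoms, so the function
$$y\mapsto\int\big(d(o,y)-2(a|y)_o\big)\,d\nu_x(a)$$
tends to infinity with $y$. At a minimum $y$ we have $2\int(a|y')_y\,d\nu_x\le d(y,y')+C$ for every $y'$. Take $y'$ at distance $r_0$ along a ray to $\xi\in Z$, where $r_0$ is a large uniform constant. This shows that $\nu_x\{a:(a|\xi)_y\ge r_0\}\le3/4$ for every $\xi$. Hence $I(x,y)\ge c_0$ for a uniform $c_0>0$. Let $bx$ be a vertex satisfying this last inequality.

Let $x,x'$ be neighbours, and put $y=bx$ and $y'=bx'$. Since $I(x,y)\ge c_0$, the triangle inequality for $\rho_y$ shows that $A=\{a:(a|y')_y\le C\}$ has $\nu_x$-measure at least $c$. Likewise $A'=\{a:(a|y)_{y'}\le C\}$ has $\nu_{x'}$-measure, and hence $\nu_x$-measure, at least $c$. If $d(y,y')$ exceeds a constant, every geodesic from $A$ to $A'$ passes within $C$ of every vertex $z\in[y,y']$. Then $I(x,z)\ge c$ for all these $z$. Hence $d(y,y')\le C\lambda(x)$.

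Finally, suppose that $x_i\to\xi\in Z$ but $y_i=bx_i\to\zeta\ne\xi$. We have
$$(a|a')_{y_i}\ge(a|a')_o-(a|y_i)_o-(a'|y_i)_o-C,$$
and the subtracted terms stay bounded for $a,a'$ near $\xi$. Since $\nu_{x_i}\to\delta_\xi$, this forces $I(x_i,y_i)\to0$, a contradiction. ∎

**Proposition 5.2.** *There is $\alpha>0$ such that $\mathbb E\lambda^{1+\alpha}\le C$ for all $g$.*

*Proof.* For neighbours, $\lambda(x)\le(2|S|)^{2p}\lambda(x')$. So for a small uniform $\alpha$ and any $L>0$, Proposition 4.2 applies to the weight $w=\min(\lambda,L)^\alpha$. Apply (2.2), then Proposition 4.2 for each $y$, then (2.2) backwards. The modular factors cancel, and we obtain
$$\mathbb E(w\lambda)\le C\,\mathbb E\Big(w(x)\sum_yW(x,y)^p\Big).$$
By Jensen's inequality, (2.1) and the choice of $p$, the inner sum is at most $C$. Thus $\mathbb E\min(\lambda,L)^{1+\alpha}\le C\,\mathbb E\min(\lambda,L)^\alpha$. Apply Hölder's inequality and let $L\to\infty$. ∎

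Let $b':X_{hg}\to X_h$ be the map of Lemma 5.1 for $g^{-1}$.

**Random setting.** Fix $h,g\in G$, and let $u$ be uniformly distributed in $U$. Put $X=X_h$ and $Y=X_{hug}$. Composing with the short maps between $X_h$ and $X_{hu}$ gives random maps $b:X\to Y$ and $b':Y\to X$. For an edge $e=\{y,y'\}$ of $Y$, put $|e|=1+d(b'y,b'y')$. Say that $e$ *passes within $r$* of $x\in X$ if $(b'y|b'y')_x\le r$.

**Proposition 5.3.** *The group $G$ is unimodular. In the random setting, for all $x,x'\in X$, $r\ge0$ and $D\ge1$:*

(a) *$\mathbb E\,d(bx,bx')^{1+\alpha}\le C\,d(x,x')^{1+\alpha}$.*

(b) *$\mathbb E\sum_e|e|^\alpha\le C2^{Cr}$, where the sum is over the edges passing within $r$ of $x$.*

(c) *With probability at least $1-CD^{-c}$, some $y\in Y$ satisfies $d(bx,y)\le D$ and $d(b'y,x)\le D$.*

*Proof.* For neighbours, (a) follows from Lemma 5.1, Proposition 5.2 and (2.3). The general case follows from Minkowski's inequality. By (2.3), it suffices to prove (b) and (c) when $x$ is the root of $X_u$, $Y=X_{ug}$, and $b,b'$ are the maps of Lemma 5.1.

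An edge $e$ passes within $r$ of at most $C2^{Cr}|e|$ vertices. So (2.2) and Proposition 5.2 for $g^{-1}$ give (b), with an extra factor $\Delta(g)$ on the right.

Let $r$ be large and put $\pi=b'b$. Let $x'$ be the position of the walk from $x$ after $n=\lceil C_2r\rceil$ steps. Since $P^n(x,v)\le\kappa^n$ for all $v$, we can choose $C_2$ so that $d(x,x')\ge3r$ except with probability $2^{-r}$.

By (2.2) with $g=1$ and the symmetry of $P$, every position of the walk is distributed as the root, and the law of $(x,x')$ is symmetric. In particular $\mathbb E\,d(bx,bx')\le Cr$. Using Lemma 3.1(b) and this symmetry, we find that with probability at least $1-C2^{-cr}$,
$$d(x,x')\ge3r,\qquad(x'|\pi x)_x<r,\qquad(x|\pi x')_{x'}<r,\qquad d(bx,bx')\le2^r.$$
On this event $(x'|\pi x')_x>2r$. So $\pi x\ne\pi x'$, and hyperbolicity gives $(\pi x|\pi x')_x\le r+C$. Thus $\rho_x(\pi x,\pi x')\ge c2^{-\varepsilon r}$.

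Apply the triangle inequality for $\rho_x$ to the $b'$-image of a geodesic $[bx,bx']$. This geodesic has at most $2^r$ edges, so one of them, $e$, passes within $Cr$ of $x$.

For one fixed large $r$, such an edge exists with probability at least $1/2$. The preliminary form of (b) then gives $\Delta(g)\ge c$ for all $g$. Hence $\Delta=1$, which proves unimodularity and (b).

By (b), for a large constant $C_3$, all edges passing within $Cr$ of $x$ have $|e|\le2^{C_3r}$, except with probability $C2^{-r}$. An endpoint $y$ of our edge then satisfies $d(bx,y)\le2^r$ and $d(b'y,x)\le Cr+2^{C_3r}$. This proves (c). ∎

## 6. A Morse lemma in probability

We remain in the random setting. A family of random variables is *tight* if the probability of exceeding $L$ tends to zero as $L\to\infty$, uniformly over the family. All families below range over all $h$ and $g$.

**Lemma 6.1.** *There are $0<\beta'<\beta<1$ with the following property. Let $x_0,\dots,x_n$ be a geodesic in $X$, and put $y_i=bx_i$. With probability at least $1-Cn^{-c}$,*
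$$d(y_i,y_{i+1})\le n^{\beta'}\ \text{ for all }i,\qquad d(y_i,y_j)\ge n^\beta\ \text{ whenever }|i-j|\ge n/4.$$

*Proof.* We may assume that $n$ is large. Let $c_2\le1$ be an exponent valid in Proposition 5.3(c). Put
$$\sigma=\frac\alpha{1+\alpha},\quad\chi=\frac{c_2}4,\quad\eta=\frac{\chi\sigma^2}4,\quad\beta=1-\frac{\chi\sigma}2,\quad\beta'=1+\eta-\sigma.$$
The function $v\mapsto(v|x_n)_{x_0}$ is $1$-Lipschitz and equals $i$ at $x_i$. Let $f:Y\to[0,n]$ be its composition with $b'$.

For an edge $e=\{y,y'\}$, put $s(e)=(|f(y)-f(y')|-C)_+$. Then $s(e)\le|e|$. By hyperbolicity, for suitable $C$, the edge $e$ passes within $C$ of at least $s(e)$ of the vertices $x_i$. Proposition 5.3(a),(b) therefore give
$$\mathbb E\sum_es(e)^{1+\alpha}\le Cn,\qquad\mathbb E\sum_id(y_i,y_{i+1})^{1+\alpha}\le Cn.$$
Except with probability $Cn^{-\eta}$, both sums are at most $n^{1+\eta}$. By Hölder's inequality, any $l$ of the numbers $s(e)$, or any $l$ of the numbers $d(y_i,y_{i+1})$, then have sum at most
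$$n^{1+\eta}(l/n)^\sigma.\tag{6.1}$$
Taking $l=1$ gives the first assertion.

Apply Proposition 5.3(c) with $D=\sqrt n$ at every index divisible by $\lceil n^{1-\chi}\rceil$. The total probability of failure is at most $Cn^{-\chi}$. Together with (6.1), this gives for every $i$ a vertex $z_i\in Y$ with
$$d(y_i,z_i)\le n^{1+\eta-\chi\sigma}+\sqrt n\le n^\beta,\qquad|f(z_i)-i|\le n^{1-\chi}+\sqrt n.$$
If $d(y_i,y_j)<n^\beta$, a geodesic $[z_i,z_j]$ has at most $3n^\beta$ edges. By (6.1),
$$|f(z_i)-f(z_j)|\le Cn^\beta+3n^{1-\eta}.$$
Hence $|i-j|<n/4$ when $n$ is large. ∎

**Proposition 6.2.** *The variables $d\big(m_{hug}(t),\,b(m_h(t))\big)$, for $t\in T$, form a tight family.*

*Proof.* A point close to all three sides of an ideal triangle is close to its centre. By Proposition 5.3(a), it therefore suffices to prove the following. If $(x_i)_{i\in\mathbb Z}$ is a geodesic of $X$ with endpoints $a_-,a_+$, then the distance from $bx_0$ to a geodesic $(a_-,a_+)$ of $Y$ is tight.

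Put $y_i=bx_i$. Apply Lemma 6.1 to the segments indexed by $[-n/2,n/2]$, for all powers of two $n\ge n_0$. With probability at least $1-Cn_0^{-c}$, we obtain $d(y_i,y_{i\pm1})\le C(n_0+|i|)^{\beta'}$ for all $i$, and
$$d(y_i,y_j)\ge m^\beta\quad\text{if }i\le0\le j\text{ and }m=\max(-i,j)\ge n_0.\tag{6.2}$$

Let $z$ be a centre of the triangle $(y_0,a_-,a_+)$ in $Y$. Since $y_j\to a_+$,
$$\sum_{j\ge0}\rho_z(y_j,y_{j+1})\ge\rho_z(y_0,a_+)\ge c.$$
So some $j\ge0$ has $\rho_z(y_j,y_{j+1})\ge c(j+1)^{-2}$. For this $j$,
$$d(z,y_j)\le C\log(j+2)+d(y_j,y_{j+1})\le C(n_0+j)^{\beta'}.$$
The same argument gives an index $i\le0$ with the corresponding bound. With $m=\max(-i,j)$, we get $d(y_i,y_j)\le C(n_0+m)^{\beta'}$. Since $\beta'<\beta$, (6.2) bounds $m$ in terms of $n_0$. Hence $d(y_0,z)$ is bounded in terms of $n_0$ alone. ∎

**Corollary 6.3.** *The following hold, with constants independent of $h,g\in G$ and $q\in Q$.*

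(a) *For every $R_1$ there is $R_2$ such that $\ell_h(q)\le R_1$ implies $\mathbb P\big(\ell_{hug}(q)\le R_2\big)\ge2/3$.*

(b) *For every $R_2$ there is $R_3$ such that $\ell_h(q)>R_3$ implies $\mathbb P\big(\ell_{hug}(q)\le R_2\big)\le1/3$.*

*Proof.* Apply Proposition 6.2 to the four triples of $q$. For (a), combine it with Proposition 5.3(a). For (b), combine it with Lemma 6.1 for a geodesic joining the two most distant centres. ∎

## 7. Proof of the Main Theorem

**Lemma 7.1.** *Let $O$ be a neighbourhood of a point $q\in Q$. There is a finite set $Q_0\subset Q$ such that, for every $g\in G$, with probability at least $1/2$ some vertex $y\in X_{ug}$ satisfies $yQ_0\cap O\ne\emptyset$.*

*Proof.* We may assume that $O=O_1\times\dots\times O_4$, with the $O_i$ disjoint. Use the random setting with $h=1$.

Call $y\in Y$ *$L$-bad* if, in $X_u$, the centre of $yt_0$ is more than $L$ away from $b'y$. By Propositions 6.2 and 5.3(a), applied to $g^{-1}$, the probability that the root is $L$-bad tends to zero as $L\to\infty$, uniformly in $g$. By (2.2) and (2.3), for any $v\in X_1$, the expected number of $L$-bad vertices $y$ with $d(b'y,v)\le D$ is at most $C2^{CD}$ times this probability.

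Choose $D$ by Proposition 5.3(c), and then $L$, so that the following holds for every $v\in X_1$. With probability at least $11/12$, some vertex $y$ is not $L$-bad and satisfies $d(bv,y)\le D$ and $d(b'y,v)\le D$. For such a $y$, the centre $m_1(yt_0)$ is within $C(D+L)$ of $v$.

Now choose $v_1,\dots,v_4\in X_1$ so close to the entries of $q$ that every triple centred within $C(D+L)$ of $v_i$ has an entry in $O_i$. With probability at least $2/3$, we get vertices $y_1,\dots,y_4$ such that $y_it_0$ has an entry in $O_i$ and $d(bv_i,y_i)\le D$.

By Proposition 5.3(a), there is $R$, depending on the $v_i$ but not on $g$, such that with probability at least $1/2$ we also have $d(y_1,y_i)\le R$ for all $i$. Let $Q_0$ consist of all distinct quadruples whose entries belong to triples $\gamma t_0$ with $\gamma$ of $S$-length at most $R$. Then $y_1Q_0$ meets $O$. ∎

**Proposition 7.2.** *For every $R$ there is $R^*$ such that $\ell_1(q)\le R$ implies $\ell_k(q)\le R^*$ for all $k\in G$.*

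*Proof.* The space $\mathcal N=\Gamma\backslash(Q\times G)$ is locally compact Hausdorff, and $G$ acts on it from the right. The function $\ell(q,h)=\ell_h(q)$ descends to $\mathcal N$.

Let $\mu$ be the law of $ug$, where $u$ is uniform in $U$ and $g$ is independent of $u$ with full support in $G$. Put $\mathcal Pf(z)=\int f(zg)\,d\mu(g)$. This operator preserves $C_0(\mathcal N)$.

Fix $q$ and $k$. Choose a compact neighbourhood $O$ of $q$ on which $\ell_1\le R+C$ and $\ell_k\ge\ell_k(q)-C$. Let $\mathcal K\subset\mathcal N$ be the image of $O\times\bar U$. Then $\ell\le R_1$ on $\mathcal K$, where $R_1$ depends only on $R$. Let $R_2$ and $R_3$ be given by Corollary 6.3. They too depend only on $R$.

*Step 1: a stationary measure that charges $\mathcal K$.* Take $Q_0$ from Lemma 7.1. Let $\Pi_0$ be the image in $\mathcal N$ of counting measure times Haar measure on $Q_0\times U$. By properness, each $\Gamma$-orbit meets $O\times\bar U$ at most $N$ times, counted with multiplicity, for some $N$. For every $g$, unimodularity gives
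$$N\,\Pi_0(\mathcal Kg)\ge\sum_{q'\in Q_0}\sum_{y\in\Gamma}\int_U1_O(yq')1_U(yvg^{-1})\,dv=\int_U\sum_{y\in X_{ug}}|yQ_0\cap O|\,du\ge\frac12.$$
So every translate of the finite measure $\Pi_0$ gives $\mathcal K$ mass at least $1/(2N)$. Take a vague limit point of the Cesàro averages of $\Pi_0*\mu^{*n}$, and normalise it. This is a $\mathcal P$-stationary probability measure $\Pi$ with $\Pi(\mathcal K)>0$.

*Step 2: almost every point of $\mathcal K$ has a bounded orbit.* By the mean ergodic theorem, the Cesàro averages of $\mathcal P^n1_{\{\ell\le R_2\}}$ converge in $L^2(\Pi)$ to a function $f$ with $\mathcal Pf=f$. Stationarity gives
$$\iint|f(zg)-f(z)|^2\,d\mu(g)\,d\Pi(z)=2\|f\|^2-2\langle\mathcal Pf,f\rangle=0.$$
For $n\ge1$, the measure $\mu^{*n}$ is the law of $u$ times an independent element. So Corollary 6.3 shows that, almost everywhere, $f\ge2/3$ on $\mathcal K$ and $f\le1/3$ on $\{\ell>R_3\}$. Since $zg$ also has law $\Pi$, almost every $z\in\mathcal K$ satisfies $\ell(zg)\le R_3$ for $\mu$-almost every $g$.

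Represent one such $z$ by $(q',u)\in O\times\bar U$. Since $\mu$ has full support, there is $g$ with $ug\in kU$ and $\ell_{ug}(q')\le R_3$. Then $\ell_k(q)\le\ell_k(q')+C\le CR_3+C$. ∎

*End of the proof of the Main Theorem.* Since $\ell_1(\gamma q)=\ell_{\iota(\gamma)^{-1}}(q)$, Proposition 7.2 gives
$$\ell_1(q)\le R\ \Longrightarrow\ \ell_1(\gamma q)\le R^*\qquad\text{for all }\gamma\in\Gamma.$$

Suppose two triples $t,t'$ have centres within a bounded distance of $x\in X_1$. By (U), choose a third triple $t''$ whose entries are uniformly $\rho_x$-separated from each other and from those of $t$ and $t'$. Pass from $t$ to $t''$ to $t'$, changing one entry at a time. Each of the six steps takes place inside a quadruple with bounded $\ell_1$. So the centres of $\gamma t$ and $\gamma t'$ are at a distance bounded independently of $\gamma$.

It follows that the maps
$$\Phi_\gamma(x)=m_1(\gamma xt_0)\tag{7.1}$$
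are uniformly Lipschitz, and that $\Phi_\gamma\Phi_{\gamma'}$ is uniformly close to $\Phi_{\gamma\gamma'}$. They are therefore uniform quasi-isometries of $X_1$, and $\Phi_\gamma$ induces $\gamma$ on $Z$.

Uniform quasi-isometries that move a base point a bounded distance are equicontinuous on $Z$, and so are their inverses. By the Arzelà–Ascoli theorem, $H$ is locally compact and acts properly on $T$. Formula (7.1) defines a proper cobounded quasi-action of $H$ on $X_1$. By the Švarc–Milnor lemma, $H$ is compactly generated and quasi-isometric to $X_1$.

Finally, $H\times G$ acts properly on $T\times G$, and $\Gamma$ acts properly and cocompactly there. So $\Gamma\to H\times G$ has finite kernel and discrete cocompact image. ∎

## 8. Lie foliations

We use three known results.

* **(F1)** [CCMT] A unimodular, non-elementary, hyperbolic locally compact group acts minimally on its boundary. If that action is faithful, the group is either totally disconnected or an open subgroup of the isometry group of a rank one symmetric space.
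* **(F2)** (Auslander, Wang; see [Ge].) Let $D$ be a cocompact lattice in a connected Lie group $L$, and let $A$ be the largest connected amenable normal subgroup of $L$. Then $D\cap A$ is cocompact in $A$, and $D$ projects to a cocompact lattice in the adjoint group of $L/A$.
* **(F3)** [BFS] Let $L\ne1$ be a connected centre-free semisimple Lie group without compact factors. Let $H$ be a compactly generated, totally disconnected, locally compact group with trivial amenable radical. Suppose that a cocompact lattice of $H\times L$ projects densely to both factors and injectively to $L$. Suppose also that its intersection with $K\times L$, for $K<H$ compact open, projects to an irreducible lattice of $L$. Then, up to finite index, $H$ is a finite product of simple algebraic groups over non-archimedean local fields.

The group $H$ of the Main Theorem is unimodular, because $H\times G$ contains a lattice. So (F1) applies to it.

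**Lemma 8.1.** *For a minimal Lie foliation, take $\Gamma=\pi_1M$ and $\iota=\mathrm{hol}$. There is an admissible pair $(U,S)$ for which $X_h$ is quasi-isometric to the fibre $\mathrm{dev}^{-1}(h)$.*

*Proof.* Choose a compact set whose translates cover $\widetilde M$, and choose $U$ containing its image in $G$. Choose a section $s:U\to\widetilde M$, not necessarily continuous, with relatively compact image. Define $j_h:X_h\to\mathrm{dev}^{-1}(h)$ by $j_h(x)=x\,s(x^{-1}h)$.

By local triviality, fibrewise distance is bounded on compact sets of pairs lying in a common fibre. So the image of $j_h$ is $R_0$-dense for a uniform $R_0$. For the same reason, $d(j_h1,j_hf)$ is bounded for each fixed $f$.

Let $S$ consist of all $f\ne1$ such that $d(j_h1,j_hf)\le2R_0+1$ for some $h$. This set is symmetric, and it is finite by proper discontinuity. Subdividing fibrewise geodesics gives $d(x,x')\le d(j_hx,j_hx')+2$. Also $j_h$ is uniformly Lipschitz. Both assertions follow. ∎

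**Lemma 8.2.** *Suppose the Main Theorem applies to a Lie foliation with simply connected leaves. If $H$ is totally disconnected, then it is discrete.*

*Proof.* Let $\Gamma'$ be the image of $\Gamma$ in $H$. A nontrivial normal subgroup of $\Gamma'$ is unbounded, since otherwise it would act trivially on $Z$. By minimality, its limit set is $Z$ and it fixes no point of $Z$. So it contains a nonabelian free group, and the attracting points of its loxodromic elements are dense. Therefore:

> $(*)$ Every nontrivial normal subgroup of $\Gamma'$ is nonamenable and has trivial centraliser in $\Gamma'$.

The same reasoning shows that $H$ has trivial amenable radical.

Since the leaves are simply connected, $\Gamma$ is a subgroup of $G$. Let $J\times\bar G$ be the largest centre-free semisimple quotient of $G$, with $J$ compact. The kernel of this quotient is solvable, so by $(*)$ its intersection with $\Gamma$ maps trivially to $H$. Conversely, $\ker(\Gamma\to H)$ is discrete in $G$ and normalised by a dense subgroup, so it is central. Thus $\Gamma'$ embeds densely in $J\times\bar G$.

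Let $K<H$ be compact open, and suppose that $D=\Gamma'\cap K$ is infinite. The preimage of $K$ in $\Gamma$ is a cocompact lattice of $G$. Hence $D\cap J$ is amenable, and by (F2), $D$ projects to a cocompact lattice of $\bar G$.

If a subgroup $B$ is commensurated by $\Gamma'$, the identity component $B^\circ$ of its Zariski closure is normal in $J\times\bar G$. For $B=D\cap J$, this component is solvable by the Tits alternative, and hence trivial. So $D\cap J$ is finite, and $\bar G\ne1$.

The normal subgroup $\Gamma'\cap J$ is therefore discrete in $H$. Each of its elements centralises an open subgroup of $H$, hence a finite-index subgroup of $D$, hence $D^\circ$. Since $\Gamma'\cap D^\circ$ is an infinite normal subgroup of $\Gamma'$, $(*)$ gives $\Gamma'\cap J=1$.

So $\Gamma'$ is a cocompact lattice of $H\times\bar G$ that injects into $\bar G$. The lattice $D$ is irreducible, since otherwise two complementary factors of $\bar G$ would meet $\Gamma'$ in commuting nontrivial normal subgroups. By (F3), $H$ is quasi-isometric to a product of Bruhat–Tits buildings. An unbounded such product is hyperbolic only if it is a tree. This contradicts the connectedness of $Z$. Hence $D$ is finite, and so is its closure $K$. ∎

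*Proof of Theorem A.* The fibres of $\mathrm{dev}$ are hyperbolic with boundary $S^{n-1}$, so Lemma 8.1 and the Main Theorem apply. The leaves are aspherical, so $\ker\mathrm{hol}$ is torsion-free. Hence $\Gamma\to H\times G$ is injective.

If the leaves are simply connected, $H$ is a Lie group by (F1) and Lemma 8.2. If $n\le4$, the same conclusion holds because a locally compact group acting faithfully on a connected manifold of dimension at most three is a Lie group [MZ, Par].

Assume now that $H$ is a Lie group. By (F1), it is discrete or open in $\mathrm{Isom}(E)$ for a rank one symmetric space $E$. In the discrete case, let $E$ be a contractible Rips complex of $H$.

Stabilisers for the action of $\Gamma$ on $E\times G$ are finite subgroups of $\ker\mathrm{hol}$, so this action is free. Since $E$ is contractible, there is an equivariant map $f:\widetilde M\to E$. The map $(f,\mathrm{dev})$ induces a bijection of leaves. Corresponding leaves are aspherical, and the map identifies their fundamental groups with $\ker\mathrm{hol}$. So $\mathcal F$ is modelled on $\Gamma\backslash(E\times G)$.

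If $H$ is discrete, then $\Gamma_0=\ker(\Gamma\to H)$ is a cocompact lattice of $G$. It is normalised by a dense subgroup, so it is central. With $G'=G/\Gamma_0$, the model is the suspension $H\backslash(E\times G')$.

Otherwise, by (F2), a finite-index subgroup of $\Gamma$ projects to a lattice of $H^\circ\times\bar G$, where $H^\circ$ is the identity component of $H$. This lattice projects densely to both factors. Hence $\bar G\ne1$ and the lattice is irreducible. The product has real rank at least two, so the lattice is arithmetic by Margulis' theorem [Ma]. ∎

*Proof of Theorem B.* By Lemma 8.1 and the Main Theorem, $\Gamma=\pi_1M$ has a uniform cobounded quasi-action on $E$. By Tukia [Tu] and Chow [Ch], every such quasi-action is quasi-conjugate to an isometric action. Since $\Gamma$ acts properly and cocompactly on $T\times G$, its image $\bar\Gamma$ in $\mathrm{Isom}(E)\times G$ is a cocompact lattice.

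By Selberg's lemma, after passing to a finite cover, the image of $\Gamma$ in $\mathrm{Isom}(E)$ is torsion-free. Then $\bar\Gamma$ acts freely on $E\times G$. Choose a smooth equivariant map $f:\widetilde M\to E$. The map $(f,\mathrm{dev})$ exhibits $\mathcal F$ as a pullback of the homogeneous foliation on $\bar\Gamma\backslash(E\times G)$. It is faithful because both leaf spaces are $\mathrm{hol}(\Gamma)\backslash G$. ∎

## 9. Commensurators

*Proof of Theorem C.* Let $\Gamma=\mathrm{Comm}(\Lambda)$ be the abstract commensurator, a countable group. The map $\Lambda\to\Gamma$ has finite kernel, and its image $\bar\Lambda$ is commensurated. Let $G$ be the closure of the image of $\Gamma$ in the permutation group of $\Gamma/\bar\Lambda$. The stabiliser $U$ of the base coset is a compact open subgroup whose preimage in $\Gamma$ is $\bar\Lambda$.

Let $S$ be a finite symmetric generating set of $\bar\Lambda$. Then $(U,S)$ is admissible and $X_1$ is a Cayley graph of $\bar\Lambda$. So the Main Theorem applies.

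Let $\gamma\in\Gamma$ be the class of $\phi:\Lambda_1\to\Lambda_2$. In (7.1) we may take centres in $\Lambda$ itself, changing the constants by a fixed amount. For $x_1\in\Lambda_1$ we have $\gamma x_1xt_0=\phi(x_1)\gamma xt_0$. Choose the centres on representatives of $\Lambda_1\backslash\Lambda$ and extend equivariantly. This gives a $\phi$-equivariant quasi-isometry with constants independent of $\phi$. ∎

**Corollary 9.1.** *Let $\Lambda$ be the fundamental group of a closed negatively curved manifold of dimension $n\ge3$. Assume that $n\le4$, or that the Hilbert–Smith conjecture holds for $S^{n-1}$. Then either $\Lambda$ has finite index in $\mathrm{Comm}(\Lambda)$, or $\Lambda$ is isomorphic to an arithmetic lattice of rank one.*

*Proof.* Since $\Lambda$ acts faithfully on its boundary, so does $\mathrm{Comm}(\Lambda)$. The closure $H$ is a Lie group. It contains $\Lambda$ as a cocompact lattice, because both groups act properly and cocompactly on $T$. If $H$ is discrete, the index is finite. Otherwise, by (F1), $\Lambda$ is a rank one lattice with dense commensurator. Such a lattice is arithmetic [Ma]. ∎

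## 10. Dimension two

*Proof of Theorem D.* Take a number field with exactly one complex place and at least one real place, and a quaternion algebra over it that is ramified at all real places. Let $\Gamma$ be a torsion-free finite-index subgroup of the norm-one units of an order. Then $V=\Gamma\backslash\mathbf H^3$ is closed, and a real place gives an embedding $\sigma:\Gamma\to\mathrm{SU}(2)$.

By Agol's theorem [Ag], after passing to a finite cover, $V$ fibres over the circle and $b_1(V)\ge2$. Give $V$ a metric for which the fibres have curvature $-1$. Perturb the closed form of the fibration to a nonsingular closed form $\omega$ with dense periods. If the perturbation is small, the leaves of $\ker\omega$ have curvature at most $-1/2$. A primitive $f:\mathbf H^3\to\mathbb R$ of $\omega$ is a fibre bundle with contractible fibres, which are therefore planes.

Put
$$M=\Gamma\backslash(\mathbf H^3\times\mathrm{SU}(2)),\qquad\mathrm{dev}(x,k)=(k,f(x)),\qquad\mathrm{hol}(\gamma)=\Big(\sigma(\gamma),\int_\gamma\omega\Big).$$
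This defines a Lie foliation with $G=\mathrm{SU}(2)\times\mathbb R$.

The group $[\Gamma,\Gamma]$ is not virtually solvable, so its image is dense in $\mathrm{SU}(2)\times\{0\}$. Since the periods are also dense, the foliation is minimal. Since $\mathrm{hol}$ is injective, the leaves are planes. They have curvature at most $-1/2$, so they are conformally disks. By Candel's theorem [Ca], their Poincaré metrics vary continuously on $M$.

Suppose that a finite cover were a faithful pullback of a homogeneous foliation, even in the general sense of [MN, §2]. Then a finite-index subgroup $\Gamma'$ of $\mathrm{hol}(\Gamma)$ would be the image of a cocompact lattice $D$ of a connected Lie group $L$ under an epimorphism $L\to G$.

Let $A$ be as in (F2). Since $L/A$ is semisimple, $A$ maps onto the factor $\mathbb R$ of $G$. Since $D\cap A$ is cocompact in $A$, its image is an infinite amenable normal subgroup of $\Gamma'$. This is impossible, because $\Gamma'$ is a non-elementary hyperbolic group. ∎
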